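# A CURVATURE ESTIMATE FOR STABLE MINIMAL SURFACES IN $\mathbb R^4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an analogue of Schoen's curvature estimate for oriented stable minimal surfaces in $\mathbb R^4$. At distance $R$ from the boundary, one of the two Gauss maps has derivative at most $C/R$ on a ball of radius $R/C$. The constant is absolute, and nothing is assumed about area or topology.

## 1. Introduction

In [Sc], Schoen showed that an oriented stable minimal surface in $\mathbb R^3$ satisfies $|A|\le C/R$ at points whose intrinsic distance from the boundary is at least $R$. This is the local form of the theorem that complete surfaces of this kind are planes [CaPe], [FiSc], [Po].

We take up the same question for an oriented minimal immersion $x:\Sigma\to\mathbb R^4$. It is called *stable* if the second variation of area is nonnegative for all compactly supported normal fields. No bound on $|A|$ is possible, because holomorphic curves such as $\{zh=\epsilon\}\subset\mathbb C^2$ minimize area. However, the Gauss map has two components $g_\pm:\Sigma\to S^2$. A connected surface is holomorphic for some orthogonal complex structure exactly when one of them is constant. So one can hope to bound one component.

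The global problem is now well understood. Micallef [Mi1] proved that a complete oriented stable minimal surface in $\mathbb R^4$ is holomorphic if it is parabolic, or if one of $g_\pm$ omits an open set. Edelen, Franco Reyna and Minter [EdFrMi] showed that those with quadratic area growth are algebraic. Very recently Li, Wu and Zhou [LiWuZh] proved holomorphicity with no extra hypothesis. For higher codimension, under stability of finite covers, see [FrSc], [LiWa]. All of these results concern complete surfaces. We prove the local statement. Throughout, $B_R(p)$ denotes an intrinsic ball.

**Theorem 1** *There is an absolute constant $C$ with the following property. Let $\Sigma$ be an oriented stable minimal surface immersed in $\mathbb R^4$, and suppose that $B_R(p)$ has compact closure. Then*
$$\min\Big(\sup_{B_{R/C}(p)}|dg_+|,\ \sup_{B_{R/C}(p)}|dg_-|\Big)\le \frac CR .$$

Letting $R\to\infty$ recovers the holomorphicity theorem of [LiWuZh]. For surfaces in $\mathbb R^3$ we have $|dg_+|=|dg_-|$, and we recover Schoen's estimate. Write $K$ and $K^\perp$ for the Gauss and normal curvatures. Theorem 1 has the following consequences.

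**Theorem 2** *Under the same hypotheses, and with a larger absolute constant $C$:*

*(i) $|K|-|K^\perp|\le C/R^2$ at $p$.*

*(ii) For $r\le R/C$, the ball $B_r(p)$ has Kähler angle at most $Cr/R$ with respect to a constant orthogonal complex structure. Every smooth domain $\Omega\subset B_r(p)$ satisfies*
$$\operatorname{Area}(\Omega)\le (1+Cr^2/R^2)\,\mathbf M(T)$$
*for all compactly supported integral currents $T$ with the same boundary as $x_*[\Omega]$.*

Thus stability forces a surface to be almost area minimizing at a universal scale.

Theorem 1 does not follow from the global result by the usual blow-up. Rescaling at a point of maximal curvature gives a holomorphic curve, which is no contradiction. At the scale that matters, there is no bound on area or genus, and both Gauss maps may concentrate. For example, a sheet could look like $\{h^2=\epsilon z\}$ near one point and like $\{\bar h^2=\epsilon(z-1)\}$ near another, with a flat limit. Even for branched limits, the global theorem fails in general [Mi2].

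To exclude this, we turn the second variation into a contraction on a limiting Hilbert space, which plays the role of the Beurling transform. Its commutator with the coordinate $z$ defines a projection, and the diagonal entry $\sigma$ of this projection turns out to be constant along a flat sheet. Concentration of both Gauss maps then forces $\sigma\ge 2\sigma^2+(1-\sigma)^2$, up to a small error, which is impossible. We use Micallef's complex form of the second variation. We also use an identity from [LiWuZh], namely Lemma 2.1(i) below, and adapt their duality argument in section 4.

The paper is arranged as follows: section 2 collects identities; section 3 treats the case when one Gauss map stays in a cap; in section 4 we reduce both theorems to a statement about flat limits; the Beurling operator is constructed in section 5; and section 6 completes the proof.

## 2. Basic identities

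Identify $(z,h)\in\mathbb C^2$ with the matrix $x=\begin{pmatrix}z&-\bar h\\ h&\bar z\end{pmatrix}$, which is $|x|$ times a unitary matrix. For Hermitian line bundles we identify $\bar L$ with $L^{-1}$. Let $\mathcal K$ be the canonical bundle. We regard $\partial$ and $\bar\partial$ as maps from sections of $L$ to sections of $\mathcal KL$ and $\mathcal K^{-1}L$, normalized to be $\partial_z$ and $\partial_{\bar z}$ on the plane. Write $(f,g)=\int fg$, and $\|\cdot\|$ for the $L^2$ norm. Cutoffs are Lipschitz, with values in $[0,1]$.

The matrix $\partial x$ is holomorphic and has rank one. Hence there are holomorphic line bundles with $L_1L_2=\mathcal K$, and pairs $a=(a_1,a_2)^T$, $b=(b_1,b_2)^T$ of holomorphic sections of $L_1$, $L_2$, with $|a|=|b|=1$ and $\partial x=ab^T$. The Gauss maps are $g_+=[a]$ and $g_-=[b]$. Setting $a^*=(-\bar a_2,\bar a_1)^T$, and similarly for $b$, we have
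$$\bar\partial x=a^*b^{*T},\qquad \partial a=\alpha a^*,\qquad \partial a^*=0,\qquad \bar\partial a^*=-\bar\alpha a, \tag{2.1}$$
where $\alpha$ is a holomorphic section of $\mathcal KL_1^2$. The same formulas hold for $b$, with $\beta$ in place of $\alpha$. It follows that $[\bar\partial,\partial]=-|\alpha|^2$ on $L_1$. So for compactly supported sections $u$ of $L_1$,
$$\|\partial u\|^2=\|\bar\partial u\|^2+\|\alpha u\|^2 .\tag{2.2}$$
Also $|dg_+|=2|\alpha|$, $|dg_-|=2|\beta|$, and
$$K=-2(|\alpha|^2+|\beta|^2),\qquad K^\perp=\pm2(|\alpha|^2-|\beta|^2).\tag{2.3}$$
Rotations act on $a$ and $b$ by independent elements of $SU(2)$. Transposing $x$ fixes $z$ and interchanges $(a,\alpha,L_1)$ with $(b,\beta,L_2)$. Every statement below therefore has a transposed version, which we use freely.

Normal fields have the form $s\,a^*b^T-\bar s\,ab^{*T}$, with $s$ a section of $N=L_1L_2^{-1}$. For compactly supported sections $s$ of $N$ and $t$ of $N^{-1}$, define
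$$Q(s,t)=\int \bar\partial s\,\partial t-|\beta|^2st=\int\partial s\,\bar\partial t-|\alpha|^2st,\qquad Q(s)=Q(s,\bar s).$$
By (2.1) the second variation is
$$2\int\big(|\partial s|^2+|\bar\partial s|^2-|\beta s-\alpha\bar s|^2\big)=4Q(s)+4\operatorname{Re}\int\bar\alpha\beta s^2$$
(cf. [Mi1]). From now on $\Sigma$ is stable. Multiplying $s$ by unit constants and polarizing, we obtain $Q\ge0$ and
$$|Q(s,t)|^2\le Q(s)Q(\bar t),\qquad \Big|\int\bar\alpha\beta s_1s_2\Big|^2\le Q(s_1)Q(s_2).\tag{2.4}$$
For vector-valued sections, $Q$ is summed over the components.

**Lemma 2.1** *Let $u$ be a compactly supported section of $L_1$. Let $y$ be the identity matrix or $x$, so that $|y|=1$ or $|x|$.*

*(i) $Q(u\,y\bar b)=\||y|\bar\partial u\|^2$.*

*(ii) For compactly supported $t$ and $j=1,2$, we have $\big|\int\bar\beta\,(y\overline{b^*})_j\,t\,\partial u\big|\le2\|\partial t\|\,\||y|\bar\partial u\|$.*

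*(iii) If $u$ is supported in $\{|x|\le M\}$, there is a section $U$ of $L_1$ on $\Sigma$ such that $u-U$ is holomorphic and $\|U/(1+|x|)\|\le C_M\|\bar\partial u\|$.*

**Proof** By (2.1), $\bar\partial(y\bar b)=\bar\beta\,y\overline{b^*}$. The vectors $y\bar b$ and $y\overline{b^*}$ are orthogonal and have length $|y|$. This gives (i), which is [LiWuZh, Lemmas 3.1 and 4.2].

Since $\partial(y\overline{b^*})=-\beta y\bar b$, integration by parts gives
$$Q(u(y\bar b)_j,t)=\int (y\bar b)_j\,\bar\partial u\,\partial t-\bar\beta\,(y\overline{b^*})_j\,t\,\partial u .$$
Then (ii) follows from (i) and (2.4).

For (iii), let $v$ be a compactly supported section of $L_2$. Since $\partial(x^T\bar a)=b$,
$$Q(u\bar b,\,v\,x^T\bar a)-Q(u\,x\bar b,\,v\bar a)=(\bar\partial u,v)=-(u,\bar\partial v).$$
Hence
$$|(u,\bar\partial v)|\le\|\bar\partial u\|\,\||x|\bar\partial v\|+\||x|\bar\partial u\|\,\|\bar\partial v\|\le C_M\|\bar\partial u\|\,\|(1+|x|)\bar\partial v\|.$$
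The Riesz theorem gives $U$ with $(u-U,\bar\partial v)=0$ for all $v$. Q.E.D.

The remaining facts in this section do not use stability. Intrinsic balls with compact closure satisfy $\operatorname{Area}(B_s)\ge\pi s^2$. For compactly supported $\phi$, the divergence theorem gives
$$\int\frac{|\phi|^2}{|x-c|}\le2\|\phi\|\,\|\nabla\phi\|.\tag{2.5}$$

We will need cutoffs near the zero set of a function $f$ with $|f|\le M$. Set
$$\psi=1+\log\frac{M^2+1}{|f|^2+\epsilon^2},\qquad\theta_f=\theta(\nu\log\psi),$$
where $\theta=0$ on $(-\infty,1]$ and $\theta=1$ on $[2,\infty)$. Choose $\nu$ small and then $\epsilon$ small. Then $\theta_f=1$ where $|f|$ is sufficiently small, and $|f|$ tends to zero with $\nu$ on the support of $\theta_f$. Integrating $\Delta\log\psi=\Delta\psi/\psi-|\nabla\log\psi|^2$ against $|\phi|^2$ gives
$$\|\phi\nabla\theta_f\|^2\le C\nu^2\Big(\|\nabla\phi\|^2+\int|\phi|^2(\Delta\psi)_+\Big).\tag{2.6}$$
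Direct calculation shows that $\Delta\psi\le0$ for $f=x$, that $\Delta\psi\le4|\alpha|^2$ for $f=a_2$, and that $\Delta\psi\le8|a_2|/\epsilon^2$ for $f=h$.

**Lemma 2.2** *The balls below are assumed to have compact closure.*

*(i) If $F$ is a holomorphic function on $B_{2\rho}(p)$, then for all $c\in\mathbb R^4$ and $s>0$,*
$$\rho\|\nabla F\|_{B_\rho}+\frac\rho s\|F\|_{B_\rho\cap\{|x-c|<s\}}\le C\|F\|_{B_{2\rho}}.$$
*In particular $|F(p)|\le C\rho^{-1}\|F\|_{B_{2\rho}}$. The displayed estimate also holds in the limit for $L^2$-bounded sequences with $\|\bar\partial F_i\|\to0$.*

*(ii) For each $\epsilon>0$ there are $s=s(\epsilon)>0$ and a cutoff $\chi$, supported in $B_{1/2}(p)$ and equal to $1$ on $B_s(p)$, such that $\|\phi\nabla\chi\|\le\epsilon\|\nabla\phi\|$ for all $\phi\in H^1_0(B_1(p))$.*

**Proof** The gradient bound is Caccioppoli's inequality. For the other bound we may assume $s<\rho=1$ and $|c-x(p)|<2$. The function $w=\log\big(20/(s^2+|x-c|^2)\big)$ is positive and superharmonic on $B_2$. It satisfies $|\nabla w|+w^2\le C/|x-c|$, and $-\Delta w\ge s^{-2}$ where $|x-c|<s$. Let $\chi$ be a cutoff for $B_1$ in $B_{3/2}$. Since $|F|^2$ is subharmonic,
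$$\int\chi|F|^2(-\Delta w)\le\int|\nabla\chi|\,\big(|F|^2|\nabla w|+w\,|\nabla|F|^2|\big).$$
The right side is at most $C\|F\|_{B_2}^2$, by (2.5) and Caccioppoli's inequality. For sequences, the errors in these integrations by parts tend to zero.

For (ii), put the origin at $x(p)$ and multiply $\theta_x$ by a fixed cutoff for $B_{1/4}$ in $B_{1/2}$. Then apply (2.5) and (2.6). Q.E.D.

## 3. The case when one Gauss map stays in a cap

**Lemma 3.1** *Suppose that $B_2(q)$ has compact closure and that $|b_1|\ge1/2$ on it. Then there exist a meromorphic function $F$ on $B_1(q)$, whose only pole is a simple one at $q$, and a compactly supported $H^1$ section $u_0$ of $L_1$ on $B_2(q)$, holomorphic on $B_{1/2}(q)$, with the following properties. Put $\mu=\lim_{q'\to q}d(q,q')|F(q')|$.*

*(i) $\|\bar\partial u_0\|+\|\beta u_0\|\le C$ and $\pi\mu|b_1u_0|(q)=1$.*

*(ii) For an absolute constant $C_0$, the function $\zeta=C_0/F$ maps a neighborhood of $q$ in $B_{1/4}(q)$ biholomorphically onto $\{|\zeta|<2\}$. If $\delta(q)$ is the largest distance from $q$ on $\{|\zeta|\le1\}$, then $\mu\le C\delta(q)$.*

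*(iii) There is a cutoff $\chi$, supported in $B_{1/2}(q)$ and equal to $1$ near $q$, with $\|F\nabla\chi\|\le e(\delta(q))$. Here $e$ is a universal bounded function, and $e(\delta)\to0$ as $\delta\to0$.*

*(iv) $|\beta(q)|\le Ce(\delta(q))$.*

**Proof** On the open Riemann surface $B_2(q)$ there is a meromorphic function $F_0$ whose only pole is a simple one at $q$. Let $F$ minimize the $L^2$ norm on $\mathcal R=B_1\setminus B_{1/2}$ among functions $F_0+F_1$ with $F_1$ holomorphic on $B_1$. A minimizer exists by the maximum principle. Scale so that $\|F\|_{\mathcal R}=1$.

Then $\bar F1_{\mathcal R}$ annihilates holomorphic functions. By Serre duality [Se], on a connected open Riemann surface a compactly supported $(1,1)$-current with this property is $\bar\partial$ of a compactly supported $(1,0)$-current. Write the latter as $b_1u_0$. Pairing with $F_0$ gives $\pi\mu|b_1u_0|(q)=1$. The bound on $\beta u_0$ follows from $Q(u_0/b_1)\ge0$. This proves (i).

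By Lemma 2.2, $|F|\le C$ on $\partial B_{3/4}$. So $1/F$ is a proper map of degree one from $B_{3/4}\cap\{|F|>C\}$ to a disc. On this disc $x-x(q)$ is harmonic and bounded by $1$. Interior gradient estimates give (ii).

Let $\kappa$ be a fixed cutoff in the variable $\zeta$, supported in $\{|\zeta|<1\}$ and equal to $1$ near $0$. By conformal invariance $\|F\nabla\kappa\|\le C$, so $\kappa$ is one choice of $\chi$. Let $\chi_0$ be a cutoff for $B_{1/2}$ in $B_1$, and put $\phi=(\chi_0-\kappa)F$. Then $\|\nabla\phi\|=2\|\bar\partial\phi\|\le C$. When $\delta(q)$ is small, we use instead the cutoff of Lemma 2.2(ii), noting that $\phi=F$ on the support of its gradient. This proves (iii).

Finally, rotate so that $a_2(q)=0$, and set $s_1=u_0/b_1$ and $s_2=\chi a_2F/b_1$. Then $Q(s_1)\le C$ and $Q(s_2)\le C\|F\nabla\chi\|^2$. Apply Stokes' theorem to the $(1,0)$-form $\chi\bar a_1\beta u_0F/b_1^2$. Since $\bar\partial\bar a_1=-\bar\alpha a_2$,
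$$\pi\mu\,|\beta u_0/b_1^2|(q)\le\Big|\int\bar\alpha\beta s_1s_2\Big|+C\|\beta u_0\|\,\|F\nabla\chi\| .$$
Now (iv) follows from (i) and (2.4). Q.E.D.

After scaling, (iv) gives
$$|\beta(q)|\le C/R\qquad\text{whenever }|b_1|\ge1/2\text{ on }B_R(q).\tag{3.1}$$

## 4. Reduction to a flat limit

For $q\in B_R(p)$ put $d(q)=R-d(p,q)$. Let $\ell(q)$ be the largest $\ell\le d(q)$ such that one of $|\alpha|$, $|\beta|$ is at most $1/(10\ell)$ throughout $B_\ell(q)$. On each surface $d/\ell$ is bounded. Theorem 1 follows once we show that the bound is absolute.

Suppose that it is not. On a sequence of surfaces $\Sigma_i$, choose $o_i$ where $d/\ell$ is at least two thirds of its supremum, and rescale so that $\ell(o_i)=8$. Then, for some $R_i\to\infty$:

* on each ball of radius $4$ centered in $B_{R_i}(o_i)$, either $|\alpha|\le1/40$ or $|\beta|\le1/40$;
* both $|\alpha|$ and $|\beta|$ exceed $1/100$ somewhere on $B_{10}(o_i)$.

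We take all limits along a fixed nonprincipal ultrafilter and usually omit the index $i$. Let $\chi_\infty$ be a logarithmic cutoff between the radii $\sqrt{R_i}$ and $R_i$. If the origin is within bounded distance of $x(o_i)$, then $(1+|x|)|\nabla\chi_\infty|\to0$ uniformly.

Let $X$ be the ultralimit of the pointed spaces $(\Sigma_i,o_i)$. It is a complete geodesic space, though not necessarily locally compact. Let $Z_\alpha\subset X$ consist of the points represented by a sequence along which $|\alpha|\to\infty$, and define $Z_\beta$ likewise. These sets are at least $4$ apart. Diagonal arguments show that they are closed and that distances to them are attained. They also show that $\alpha$ is uniformly bounded on bounded sets at positive distance from $Z_\alpha$.

The *regular set* $X\setminus(Z_\alpha\cup Z_\beta)$ is a smooth minimal surface, and the convergence is smooth on its compact subsets.

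Near a point $p\in Z_\alpha$, Lemma 3.1 applies after a rotation. Call $p$ a *branch point* if $\lim\delta(q_i)>0$ for some $q_i\to p$. In that case the immersions converge smoothly, in the charts $\zeta$, to a minimal disc which is branched at $0$. A small subdisc is a neighborhood of $p$ in $X$, and its other points are regular.

**Proposition 4.1** *Let $\Omega$ be a component of the regular set on which $\beta\not\equiv0$. Then $\alpha\equiv0$ on $\Omega$, and $\overline\Omega\cap Z_\alpha=\emptyset$.*

**Proof** *Step 1.* We rule out two cases together:

* (a) $\alpha\not\equiv0$ on $\Omega$, and $p$ is any point of $\Omega$;
* (b) $\alpha\equiv0$ on $\Omega$, and $p\in\overline\Omega\cap Z_\alpha$ is a branch point.

In both cases there are conformal charts $\zeta$, centered at points tending to $p$, in which the immersions converge smoothly. Put the origin of $\mathbb R^4$ at $\zeta=0$, and arrange that $|b_1|\ge1/2$ on the chart. In case (b), arrange also that $a_2=0$ in the limit. The limit $z$ is then holomorphic and vanishes to some order $m\ge2$.

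Choose an annulus about $0$ on which the limit $\beta$ has no zeros, and in case (a) neither has $\alpha$. Let $\kappa$ be a smooth cutoff which changes from $1$ to $0$ across this annulus, and set $f=b_1\bar\partial\kappa/\zeta$. On the limit surface,
$$f=\partial\xi_1+\bar\partial\xi_2$$
with $\xi_1,\xi_2$ smooth and compactly supported in the annulus. In case (a) this follows from $[\bar\partial,\partial]=|\alpha|^2$ on $L_1^{-1}$. In case (b) it holds because $a_1$ is parallel and $(a_1,f)=-\pi z_\zeta(0)=0$.

Transplant the $\xi_j$ to $\Sigma_i$, and put $f_i=\partial\xi_1+\bar\partial\xi_2$ there. Apply Lemma 2.1(ii) with $t=\xi_1b_j^*/\bar\beta$ and sum over $j$. This gives $|(u,f_i)|\le C\|\bar\partial u\|$ for all compactly supported $u$, with $C$ independent of $i$. Hence $\bar\partial V_i=f_i$ for some sections $V_i$ of $L_2$ that are bounded in $L^2$. Set
$$v=\chi_\infty(\kappa b_1/\zeta-V_i),\qquad t=v\,x^T\bar a .$$
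The section $t$ lies in $H^1$, since $x$ vanishes at the pole. So $Q(\bar t)=\||x|\bar\partial v\|^2\to0$. On the chart, $v$ converges to $(1/\zeta+\text{holomorphic})\,b_1$.

In case (a), Lemma 2.1(ii) gives $\alpha\,\partial v=0$ in the limit. Then $v$ is parallel, which is impossible near a pole. This is essentially the argument of [LiWuZh].

In case (b), let $s=\kappa(\zeta/\epsilon)\,\partial\zeta/b_1^2$. For fixed small $\epsilon$, $Q(s)$ is bounded, so $Q(s,t_1)\to0$. In the limit $t_1=vz/a_1$, and therefore
$$\frac{\partial\zeta}{b_1^2}\,\partial t_1=\Big(\frac{m-1}{m\zeta}+O(1)\Big)\partial\zeta .$$
Also $\beta$ is bounded and $|st_1|\le C|\partial\zeta|$. Thus $\lim Q(s,t_1)=-\pi(m-1)/m+O(\epsilon)$, a contradiction.

*Step 2.* Suppose that $p\in\overline\Omega\cap Z_\alpha$ is not a branch point. Take $q\in\Omega$ near $p$, and $q_i\to q$. By a diagonal argument, $\delta=\lim\delta(q_i)$ tends to zero as $q\to p$.

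Take $F,u_0,\chi$ from Lemma 3.1 at $q_i$, and let $U$ be given by Lemma 2.1(iii) for $u_0$. Since $U$ is holomorphic on $B_{1/2}(q_i)$, the residue theorem gives
$$\pi\mu|b_1U|(q_i)\le C\|F\nabla\chi\|\le\tfrac12$$
when $\delta$ is small. So $u=\chi_\infty(u_0-U)$ satisfies $|u(q_i)|\ge1/(C\delta(q_i))$ and $\|\bar\partial u\|\to0$.

On each compact subset of $\Omega$, $\|\beta u\|$ is bounded independently of $i$ and $q$. By the maximum principle, $u$ converges on $\Omega$ to a holomorphic section. This limit is parallel by Lemma 2.1(ii), so its norm is a constant, bounded independently of $q$. Letting $q\to p$ gives a contradiction. Q.E.D.

**Corollary 4.1** *The limit of $g_-$ is constant on any ball which is centered at a point of $Z_\alpha$ and does not meet $Z_\beta$.*

**Proof** Every regular component meeting the ball has a point of $Z_\alpha$ in its closure, so $\beta\equiv0$ on it. Consider a limit of minimizing geodesics from the center, and fix $\epsilon>0$. The points on it that are limits of points with $|\beta|\ge\epsilon$ form a closed subset of $Z_\alpha$. By Lemma 3.1(iv) they are branch points, so there are finitely many. Since $\beta$ is bounded along the geodesics and $\epsilon$ is arbitrary, its integral along them tends to zero. Q.E.D.

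The rest of the paper is devoted to the following statement.

**Proposition 4.2** *The regular set contains no flat open disc $D$ with one radius ending at a point $p_1\in Z_\beta$ and another ending at a point $p_2\in Z_\alpha$.*

**Proof of Theorem 1** If $Z_\alpha$ and $Z_\beta$ are both empty, then $\alpha\to0$ or $\beta\to0$ on bounded sets, by Proposition 4.1. If only $Z_\beta$ is empty, then $\beta\to0$ on bounded sets, by Corollary 4.1 and (3.1). The transposed case is the same. Each of these contradicts our choice of $o_i$.

If both sets are nonempty, choose a point at the same distance $d$ from each. The ball of radius $d$ about it is regular, and it is flat by Proposition 4.1. Composing the exponential map with $x$ shows that it is a Euclidean disc. This contradicts Proposition 4.2. Q.E.D.

**Proof of Theorem 2** By (2.3), $|K|-|K^\perp|=4\min(|\alpha|^2,|\beta|^2)$, which gives (i). For (ii), we may assume that $\beta$ is the bounded component and that $b_2(p)=0$. Then $|b_2|\le Cr/R$ on $B_r(p)$. The standard Kähler form restricts to $1-2|b_2|^2$ times the area form, and it is an exact calibration. Q.E.D.

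## 5. The Beurling operator

Suppose that $D,p_1,p_2$ are as in Proposition 4.2. After a rigid motion, $h=a_2=b_2=0$ on $D$, and $z$ identifies $D$ with a disc in $\mathbb C$. The points $c_j=z(p_j)$ are distinct points of its boundary. By Corollary 4.1, $a_2\to0$ uniformly on $B_2(p_1)$, and $b_2\to0$ uniformly on $B_2(p_2)$.

On $\Sigma_i$, let $d_1$ and $d_2$ be the distances to $\{|\alpha|\ge1\}$ and $\{|\beta|\ge1\}$. Then $d_1+d_2\ge4$. Put $Y_j=\{d_j>1/2\}$, so that $B_2(p_j)\subset Y_j$. Choose uniformly Lipschitz cutoffs with $\chi_1+\chi_2=1$ and $\chi_j=0$ on $\{d_j\le1\}$. The function
$$\Psi=|h|+\chi_1|a_2|+\chi_2|b_2|$$
is uniformly Lipschitz.

For a line bundle $L$, consider sequences of sections which are bounded in $L^2$ and supported within a bounded distance of $o_i$. With the norm $\lim\|u_i\|$ they give, after completion, a Hilbert space $\mathcal L(L)$. We also use sections which belong to it only locally. The *projection onto* $\{f=0\}$ is the strong limit, as $\epsilon\to0$, of multiplication by the indicator of $\{|f|<\epsilon\}$. Let $E$ be the projection onto $\{\Psi=0\}$, and put $\mathcal H(L)=E\mathcal L(L)$.

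We write $\bar\partial u=\omega$ if the pair $(u,\omega)$ is locally represented by $(u_i,\bar\partial u_i)$. Since $u$ need not determine $\omega$, a choice of $\omega$ is always understood. We call $u$ *holomorphic* if $\bar\partial u=0$. Such a pair with bounded support is a *test section*.

For sections of $L_1$, the relation $\bar\partial u=\omega$ is equivalent to
$$(u,\bar\partial v)=-(\omega,v)\quad\text{for all test sections }v\text{ of }L_2.\tag{5.1}$$
To see this, project $(u_i,\omega_i)$ orthogonally onto the graph of $\bar\partial$ over a fixed ball. On $Y_1$, the pair also determines $\partial u$, by (2.2).

**Lemma 5.1** *If $u$ is a test section of $L_1$, then $\bar\partial(Eu)=E\bar\partial u$. On $Y_1$ we also have $\partial(Eu)=E\partial u$ and $a_2Eu=b_2Eu=\alpha Eu=0$.*

**Proof** Let $E_a$ and $E_b$ be the projections onto $\{a_2=h=0\}$ and $\{b_2=h=0\}$. Suppose first that $u$ is supported in $Y_1$. Apply (2.6) with $f=a_2$, then with $f=h$, and let $\nu\to0$. This shows that $w=E_au$ has $\nabla w=E_a\nabla u$.

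Since $h$ is harmonic, $\|w\nabla h\|\le2\|h\nabla w\|=0$. As $\bar\partial h=-\bar a_1\bar b_2$, we get $b_2w=0$. Integrating $\Delta|a_2|^2=4|\alpha|^2(1-2|a_2|^2)$ against $|w|^2$ gives $\alpha w=0$.

Where $d_2<1$ we have $E=E_a$, and the claim follows there. On $Y_1\cap Y_2$ the same argument applies to $E_b$, so $E_au=E_aE_bu=E_bu$. Put $E'=E_a+E_b-2E_aE_b$. Then $E=E_aE_b+EE'$, and $E'u=0$. Multiplication by uniformly Lipschitz functions commutes with $\nabla$ on sequences tending to zero in $L^2$, and $E$ is a strong limit of such multiplications. This proves the lemma on $Y_1$.

By transposition the lemma holds for sections of $L_2$ on $Y_2$. By (5.1), the first assertion then holds for sections of $L_1$ on $Y_2$. A partition of unity finishes the proof. Q.E.D.

On $\mathcal H$, multiplication by $z$ is a normal operator, and $\bar\partial z=\bar a_2\bar b_2$ acts as zero. Let $[f]$ denote the spectral measure of $f\in\mathcal H$ for this operator. It is the limit of the pushforwards of $|f_i|^2\,d\mathrm{Area}$ under $z$, and we identify it with its density when it has one.

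Set $\vartheta=\bar\partial\bar z=\bar a_1\bar b_1$. Then $|\vartheta|\le1$ and $\partial\vartheta=0$. For a section $u$ of $L_j$ in $\mathcal H$ with a given $\bar\partial u$, put $u'=\vartheta\,\partial u$ on $Y_j$. There $|\vartheta|u=u$ by Lemma 5.1. So for smooth $f=f(z)$,
$$\bar\partial(fu)=f\bar\partial u+f_{\bar z}\vartheta u,\qquad (fu)'=fu'+f_zu .$$

Now consider the bilinear form $B(u,v)=Q(u\bar b_1,v\bar a_1)$. By Lemma 2.1(i) and (2.4),
$$|B(u,v)|\le\|\bar\partial u\|\,\|\bar\partial v\| .$$
It is essential that the constant here is $1$. On each surface we can write $B(u,v)=(\mathcal B_i\bar\partial u,\bar\partial v)$ with $\mathcal B_i$ a contraction. Compressing the limit of the $\mathcal B_i$ to $\mathcal H$ gives a contraction
$$\mathcal B:\mathcal H(L_2^{-1})\to\mathcal H(L_1).$$
Explicitly,
$$B(u,v)=\int\vartheta\,\bar\partial u\,\partial v-\bar a_1b_2\bar\beta\,u\,\partial v-|\beta|^2\vartheta uv.\tag{5.2}$$
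By this formula, its transpose and Lemma 5.1, $B(u,v)=0$ for test sections with $Eu=0$ and $Ev=v$. For test sections in $\mathcal H$, the last two terms of (5.2) vanish on $Y_2$. Indeed $\beta v=0$ there, and $b_2$ annihilates either $\partial v$ (where $d_1<1$) or $u$ (on $Y_1$). Thus
$$(\mathcal B\bar\partial u,\bar\partial v)=\begin{cases}(u',\bar\partial v)&\text{if $u$ or $v$ is supported in }Y_1,\\ (\bar\partial u,v')&\text{if $u$ or $v$ is supported in }Y_2.\end{cases}\tag{5.3}$$

Define $S=\mathcal Bz-z\mathcal B$. Define $\tilde S$ in the same way from the transpose $\mathcal B^t$, so that $(S\omega,\tilde\omega)=-(\omega,\tilde S\tilde\omega)$. From (5.3) and a partition of unity,
$$(S\bar\partial u,\bar\partial v)=(u,\bar\partial v).\tag{5.4}$$

We will often pass from test sections to sections with $u/(1+|z|)\in\mathcal H$. This is justified by cutting off between intrinsic radii $R$ and $2R$. The resulting error in $\bar\partial u$ tends to zero in $\mathcal H$ as $R\to\infty$, because $|z|$ grows at most like the intrinsic distance. If $u\in\mathcal H$, the same is true of $z$ times the error.

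A neck may be too small to be seen by $L^2$-bounded sections. To detect it we introduce some further spaces. Fix a small $\tau>0$ and put $B^j=B_\tau(p_j)$. Consider $L^2$-bounded sequences $\eta_1,\eta_2$ of holomorphic sections of $L_1$ on $B^1$. Call the pair *tangential* if $\bar b_2\eta_1-\bar b_1\eta_2\to0$ in $L^2(B_{\tau/2}(p_1))$.

Let $\mathcal C_1$ be the closed span of the sections $z^kE\eta_1$, for $k\ge0$ and all tangential pairs. Let $\mathcal E_1$ consist of the elements of $\mathcal H(L_1^{-1})$ which are supported in $B^1$ and annihilate $\mathcal C_1$. Define $\mathcal C_2$ and $\mathcal E_2$ on $B^2$ by transposition. The spaces $\mathcal C_j$ and $\mathcal E_j$ are invariant under functions of $z$ holomorphic near $\{|z-c_j|\le\tau\}$.

**Lemma 5.2** *For $\omega_j\in\mathcal E_j$ and test sections $u,v$ in $\mathcal H$,*
$$(\mathcal B\omega_2,\bar\partial v)=(\omega_2,v'),\qquad(\mathcal B\bar\partial u,\omega_1)=(u',\omega_1),\qquad(\mathcal B\omega_2,\omega_1)=0 .$$

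**Proof** Let $u_0$ range over sequences compactly supported in $B^2$ with $\|\bar\partial u_0\|$ bounded. We do not require $\|u_0\|$ to be bounded. An element of $\mathcal H$ on $B^2$ which annihilates every $\bar\partial u_0$ is represented by holomorphic sections $F_i$. By Lemma 5.1 the pair $(F_i,0)$ is tangential, so this element lies in $\mathcal C_2$. Hence $\mathcal E_2$ lies in the closure of the elements $E\bar\partial u_0$, and we may replace $\omega_2$ by one of these.

Let $U$ be given by Lemma 2.1(iii) for $u_0$. Then $\bar\partial u_0=\bar\partial(EU)+\bar\partial((1-E)U)$, and the second summand contributes nothing to $B(u_0,v)$. So $(\mathcal BE\bar\partial u_0,\bar\partial v)=\lim B(u_0,v)$. In (5.2), $\|\beta u_0\|$ is bounded since $Q(u_0/b_1)\ge0$. Also $b_2\to0$ and $\beta v=0$ on $B^2$. This proves the first identity, and the second is its transpose.

The second identity gives $(\mathcal BE\bar\partial u_0,\omega_1)=((EU)',\omega_1)$. It remains to show that $(EU)'\in\mathcal C_1$ on $B^1$. The section $u=\chi_\infty(u_0-U)$ has $\|\bar\partial u\|\to0$. Hence for $v_0$ compactly supported in $B^1$,
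$$|Q(u\bar b_k,v_0/a_1)|\le o(1)\|\bar\partial v_0\|.$$
Here $\|\alpha v_0\|\le C\|\bar\partial v_0\|$ by stability. Also $\|\alpha U\|_{B^1}\to0$, by the formula for $\Delta|a_2|^2$. The second expression for $Q$ now shows that
$$|(\bar b_k\,\partial U/a_1,\bar\partial v_0)|\le o(1)\|\bar\partial v_0\| .$$
So $\bar b_k\partial U/a_1$ differs from a holomorphic section $\eta_k$ by $o(1)$ in $L^2(B^1)$. This pair is tangential, and $(EU)'=E\eta_1$. Q.E.D.

Near $p_1$ we regard sections of $L_1$ as functions, by dividing by $a_1$. The next lemma is where the concentration of curvature at $p_1$ is used.

**Lemma 5.3** *Let $F\in\mathcal C_1$ and $F^+=\max(\operatorname{Re}F,0)$. Then*
$$\limsup_{s\to0}\frac1{\pi s^2}\|F^+\|^2_{B_{\tau/2}(p_1)\cap\{|z-c_1|<s\}}\ \ge\ 2\limsup (F^+)^2,$$
*where the last limit is taken along the radius of $D$ ending at $p_1$.*

**Proof** Put the origin at $x(p_1)$. By Lemma 2.2(i), the square roots of both sides depend continuously on $F$. They are unchanged when an element of $z\mathcal C_1$ is added. So we may assume that $F=E\eta_1$ for a tangential pair.

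We first show that an $L^2$-bounded sequence $\eta$ of holomorphic functions on $B^1$ is equicontinuous at $p_1$. By Lemma 2.2(ii) and Caccioppoli's inequality, $\int_{B_{2s}}|\nabla\eta|^2\to0$ as $s\to0$, uniformly in $i$.

Suppose that $\eta$ oscillates by at least $\epsilon$ on $B_s(p_1)$. By connectedness, for any $n$ it takes $n$ values there which have modulus at least $\epsilon/4$ and are at least $\epsilon/(4n)$ apart. The graph $(x,8ns\eta/\epsilon)$ is a minimal surface in $\mathbb R^6$. It contains $n$ disjoint intrinsic balls of radius $s$ lying over $B_{2s}\cap\{|\eta|\ge\epsilon/8\}$. By Lemma 2.2(i),
$$n\pi s^2\le C'\epsilon^{-2}s^2+Cn^2\epsilon^{-2}s^2\int_{B_{2s}}|\nabla\eta|^2 ,$$
where $C'$ is independent of $n$ and $s$. This fails for $n$ large and then $s$ small, which proves equicontinuity.

Thus $\eta_1$ and $\eta_2$ have values at $p_1$. Since $b_2=0$ on $D$, we have $\eta_2(p_1)=0$. If $\eta_1(p_1)=0$ there is nothing to prove.

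Otherwise $|\eta_1|$ is bounded below near $p_1$. By Lemma 2.2(i), the part of a fixed small ball about $p_1$ where $|x|<s$ has area at most $C's^2$. Let $\Sigma^s$ be the component of $\{|x|<s\}$ containing $p_1$. Packing it with intrinsic balls of radius $s$ shows that its diameter is $O(s)$.

Put $\varphi=\eta_2/\eta_1$. For small fixed $s$, the graphs $(z,\bar h,\varphi)$ over $\Sigma^s$ have bounded area and no boundary in $\{|x|<s\}\times\mathbb C$. They are asymptotically holomorphic, since $a_2\to0$. Their limit is therefore a closed positive rectifiable current. By King's theorem [Ki], such a current is an analytic curve with positive integer multiplicities.

Tangentiality says that $d\bar h+\bar\varphi\,dz\to0$ in $L^2$, so this form vanishes on the limit curve. As $\varphi$ is bounded, $z$ is nonconstant on each irreducible component. There $\bar\varphi=-d\bar h/dz$ is meromorphic, so $\varphi$ is constant and the component is part of a line. There are locally finitely many components, and $\varphi(p_1)=0$. After decreasing $s$, only the line $\{h=\varphi=0\}$ remains.

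So $\Sigma^s$ converges as a varifold to $\{h=0\}$ with an integer multiplicity $n\ge1$. If $n=1$, Allard's theorem [Al] makes the convergence smooth near $p_1$, contrary to $p_1\in Z_\beta$. Hence $n\ge2$. On $\Sigma^s$ we have $E\eta_1=\eta_1$, and the lemma follows from the continuity of $\eta_1$ at $p_1$. Q.E.D.

## 6. Proof of Proposition 4.2

Let $O=\{z:|z-c_1|>\tau,\ |z-c_2|>\tau\}$ and $D'=D\cap O$. For small $\tau$ the two deleted discs are disjoint and $D'$ is connected. The constants $C$ below do not depend on $\tau$.

Let $\mathcal N_1$ be the space of sections $U$ of $L_1$ such that
$$U/(1+|z|)\in\mathcal H,\qquad\bar\partial U\in\mathcal E_2,\qquad U|_{B^1}\in\mathcal C_1,$$
and define $\mathcal N_2$ by transposition.

**Lemma 6.1** *(i) $\mathcal N_1$ contains $u-S\bar\partial u$ for every test section $u$ in $\mathcal H$. It contains $S\omega_2$ for every $\omega_2\in\mathcal E_2$.*

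*(ii) Let $g\in C_c^\infty(O)$, $U\in\mathcal N_1$ and $V\in\mathcal N_2$. Then $(g\vartheta U,V)=0$. Moreover $S(g\vartheta U)\in fU+\mathcal N_1$, where $f=f(z)$ solves $f_{\bar z}=g$ and $f=O(1/|z|)$.*

*(iii) Suppose that $\gamma\in\mathcal H(L_2^{-1})$ annihilates $\mathcal N_2$ and that $[\gamma]$ has compact support. Then $\bar\partial S\gamma=\gamma$, $S\gamma|_{B^1}\in\mathcal C_1$, and $(S\gamma)'-\mathcal B\gamma$ is holomorphic on $Y_1$.*

**Proof** By (5.4), $u-S\bar\partial u$ is holomorphic. By Lemma 5.2,
$$(S\bar\partial u,\omega_1)=((zu)'-zu',\omega_1)=(u,\omega_1),\qquad (S\omega_2,\bar\partial v)=-(\omega_2,v),\qquad(S\omega_2,\omega_1)=0 .$$
This proves (i).

For (ii), note that $fU\in\mathcal H$ and $\bar\partial(fU)=g\vartheta U+f\bar\partial U$. Here $f\bar\partial U\in\mathcal E_2$, because $f$ is holomorphic near the deleted discs. Similarly $f\bar\partial V\in\mathcal E_1$. Integrating by parts,
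$$(g\vartheta U,V)=-(f\bar\partial U,V)-(U,f\bar\partial V)=0.$$
Part (i) extends to $u=fU$ by cutting off. Applying it to this section and to $\omega_2=f\bar\partial U$ gives the second claim.

For (iii), the transpose of (i) gives
$$(S\gamma,\bar\partial v)=-(\gamma,\tilde S\bar\partial v)=-(\gamma,v),\qquad(S\gamma,\omega_1)=-(\gamma,\tilde S\omega_1)=0 .$$
The last claim is (5.3) with $u=S\gamma$. Q.E.D.

Let $P$ be the orthogonal projection onto the closed span of the sections $g(z)U$, for $g\in C_c^\infty(O)$ and $U\in\mathcal N_1$. It commutes with bounded Borel functions of $z$. Put $P^\perp=1_O(z)-P$.

We identify $\phi\in C_c^\infty(D')$ with the section $\phi a_1$, supported on the single sheet $D$. The compression of $P$ to $L^2(D')$ commutes with multiplications, so it is multiplication by a function $\sigma$ with $0\le\sigma\le1$. Let $\mathcal A=\mathcal B\vartheta$, which is a contraction of $\mathcal H(L_1)$.

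**Lemma 6.2** *The function $\sigma$ is constant. For all $\phi\in C_c^\infty(D')$,*
$$\mathcal AP\phi_{\bar z}=P\phi_z,\qquad\mathcal AP^\perp\phi_{\bar z}=P^\perp\phi_z,\qquad|\vartheta|P\phi=P\phi .$$

**Proof** Taking $u=\phi a_1$ and $v=\bar\phi b_1$ in (5.3) gives $\langle\mathcal A\phi_{\bar z},\phi_z\rangle=\|\phi_z\|^2=\|\phi_{\bar z}\|^2$. Since $\mathcal A$ is a contraction, $\mathcal A\phi_{\bar z}=\phi_z$.

Let $M=P^\perp\mathcal AP$. By Lemma 6.1(ii), $M$ commutes with $z$ over compact subsets of $O$. By Fuglede's theorem [Fu], a bounded operator commuting with a normal operator commutes with all its bounded Borel functions. So $M$ commutes with the unitary operators $e_\lambda=\exp(\lambda\bar z-\bar\lambda z)$.

The contractions $\mathcal A_\lambda=-(\lambda/\bar\lambda)\,e_\lambda^{-1}\mathcal Ae_\lambda$ then satisfy
$$\mathcal A_\lambda(\phi+\phi_{\bar z}/\lambda)=\phi-\phi_z/\bar\lambda,\qquad P^\perp\mathcal A_\lambda P=-(\lambda/\bar\lambda)M .$$
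Let $\mathcal A^R$ be their average over $|\lambda|=R$. Then $P^\perp\mathcal A^RP=0$, and $\mathcal A^R\phi\to\phi$ as $R\to\infty$. Hence
$$\|\phi-P\mathcal A^RP\phi\|\le\|P^\perp\phi\|+o(1),$$
which forces $P\mathcal A^RP\phi\to P\phi$. On the other hand, $\|P\mathcal A_\lambda P\phi\|^2\le\|P\phi\|^2-\|M\phi\|^2$ for every $\lambda$. So $M\phi=0$ for all $\phi\in C_c^\infty(D')$.

It follows that
$$\|P^\perp\phi_z\|\le\|\phi_z-\mathcal AP\phi_{\bar z}\|=\|\mathcal AP^\perp\phi_{\bar z}\|\le\|P^\perp\phi_{\bar z}\|.\tag{6.1}$$
That is, $\int(1-\sigma)(|\phi_z|^2-|\phi_{\bar z}|^2)\le0$. Replacing $\phi$ by $\bar\phi$ shows that equality holds. Now take $\operatorname{Im}\phi$ equal to a real coordinate on the support of $\operatorname{Re}\phi$. This shows that the distributional gradient of $\sigma$ vanishes, so $\sigma$ is constant.

Equality in (6.1) gives the two formulas for $\mathcal A$. Since $\|P\phi_z\|=\|P\phi_{\bar z}\|$, the first of them implies $|\vartheta|P\phi_{\bar z}=P\phi_{\bar z}$. Any $\phi$ can be written as $\phi\psi_{\bar z}$ with $\psi\in C_c^\infty(D')$, and this gives the last formula. Q.E.D.

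Define sections of $L_1$ and $L_2$ by
$$k_1(\phi)=P\phi,\qquad k_2(\phi)=\bar\vartheta\,\overline{P^\perp\bar\phi}.$$
They satisfy $k_j(f\phi)=f(z)k_j(\phi)$ and $[k_1(\phi)]=\sigma|\phi|^2$, and $[k_2(\phi)]=(1-\sigma)|\phi|^2$. The section $\vartheta k_1(\phi)$ annihilates $\mathcal N_2$, by Lemma 6.1(ii). The section $\vartheta k_2(\phi)$ annihilates $\mathcal N_1$, by definition.

By Lemma 6.2, $\mathcal B\vartheta k_1(\phi_{\bar z})=k_1(\phi_z)$. The contraction $\mathcal A$ preserves the norm of $P^\perp\phi_{\bar z}$, so $\mathcal A^*P^\perp\phi_z=P^\perp\phi_{\bar z}$. Conjugating and comparing norms gives $\mathcal B^t\vartheta k_2(\phi_{\bar z})=k_2(\phi_z)$. Thus $k_1$ and $k_2$ play transposed roles. Taking the commutator with $z$,
$$S\vartheta k_1(\phi_{\bar z})=k_1(\phi),\qquad\tilde S\vartheta k_2(\phi_{\bar z})=k_2(\phi).\tag{6.2}$$

For real $\phi$, put $w=\operatorname{Re}(\bar a_1k_1(\phi))$. Then $\operatorname{Re}(\bar b_1k_2(\phi))=\phi1_D-w$. Over an open set on which $\phi=1$, the function $w$ does not depend on $\phi$. So the measures $n_\pm=[w_\pm]$ of its positive and negative parts are well defined on $D'$, and
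$$n_++n_-\le\sigma.\tag{6.3}$$

**Lemma 6.3** *The densities $n_+$ and $n_-$ are constant. On the sheet $D$ we have $\bar a_1k_1(\phi)=\sigma\phi$.*

**Proof** By (6.2) and Lemma 6.1(iii), $\bar\partial k_1(\phi)=\vartheta k_1(\phi_{\bar z})$. In particular $k_1(\phi)$ is locally in $H^1$ on $D$. So it is an ordinary section there, and the last claim is the definition of $\sigma$.

The same lemma shows that $y=k_1(\phi)'-k_1(\phi_z)$ is holomorphic on $Y_1$. Replacing $\phi$ by $\bar z\phi$ shows that $\bar zy$ is also holomorphic. Hence $\vartheta y$ annihilates all test sections of $L_2$ supported in $Y_1$. For a cutoff $\chi$, the section $\chi\,\overline{\vartheta y}=\chi a_1b_1\bar y$ is one of these, since $\partial y$ is locally bounded. So $\vartheta y=0$, and $y=0$ by Lemma 5.1. The same reasoning applies to $k_2$ on $Y_2$.

Over an open set where $\phi=1$, it follows that $w$ is locally in $H^1$, with $\vartheta\,\partial w=0$, on both $Y_1$ and $Y_2$. Let $f(z)$ be smooth and supported in that open set. Using $\partial\vartheta=0$ and $\chi_1+\chi_2=1$,
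$$\int_{\mathbb C}f_z\,n_\pm=\sum_j\int\vartheta\,\partial(f(z))\,\chi_jw_\pm^2=-\sum_j\int f\,\vartheta\,\partial(\chi_jw_\pm^2)=0 .$$
No term arises at infinity, since $w_\pm^2$ is integrable. As $n_\pm$ are real, they are constant. Q.E.D.

**Lemma 6.4** *With $\epsilon=|\log\tau|^{-1/2}$,*
$$\sqrt{n_+}\ge\sqrt2\,\sigma-C\epsilon,\qquad\sqrt{(1-\sigma)^2+n_-}\ge\sqrt2\,(1-\sigma)-C\epsilon .$$

**Proof** Over a set where $\phi=1$, the positive part of $1_D-w$ has density $(1-\sigma)^2+n_-$. So the second inequality is the transpose of the first, and we prove the first.

Take $c_1=0$, and let the radius of $D$ ending there lie along the positive real axis. Put $q=3\tau$. Let $\kappa$ be a smooth cutoff for $\{|z-q|<\tau/2\}$ in $\{|z-q|<\tau\}$. Set
$$\gamma=\vartheta k_1\big(-\kappa_{\bar z}/(z-q)\big),\qquad G=zS\gamma-S(z\gamma).$$
Then $\|\gamma\|\le C/\tau$. By Lemma 6.1(iii), $G$ is holomorphic and $G|_{B^1}\in\mathcal C_1$. On $Y_1$ we have, modulo holomorphic sections,
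$$G'\equiv S\gamma+z\mathcal B\gamma-\mathcal B(z\gamma)=0,$$
so $G'$ is holomorphic there too. By (6.2),
$$G=k_1(\kappa)+(z-q)S\gamma.\tag{6.4}$$

Since $G=-z^2\mathcal B\gamma+2z\mathcal B(z\gamma)-\mathcal B(z^2\gamma)$, we have $\|G/(\tau+|z|)^2\|\le C/\tau$. Summing over dyadic radii, we find $\rho\in[\sqrt\tau,1/4]$ with
$$\|G\|_{B_{4\rho}(p_1)}\le C\epsilon\rho^2/\tau .$$
Apply Lemma 2.2(i) to $G$ and then to $G'$. For their restrictions to $B_\rho(p_1)$ this gives
$$[G]\le(C\epsilon\rho/\tau)^2,\qquad[G']\le(C\epsilon/\tau)^2.\tag{6.5}$$

On the sheet $D$, (6.4) gives $G(q)=\sigma$, and (6.5) gives $|G_z|\le C\epsilon/\tau$ along the radius. So $|G-\sigma|\le C\epsilon$ on the segment $(0,q]$.

Let $\chi$ be a cutoff for $B_{\rho/2}(p_1)$ in $B_\rho(p_1)$ with $|\nabla\chi|\le C/\rho$, and put $n=[\chi G^+]$. Integrate by parts as in Lemma 6.3, and use (6.5) and the Cauchy–Schwarz inequality. We obtain $|\nabla n|\le C\sqrt n\,\epsilon/\tau$. So $\sqrt n$ is Lipschitz with constant $C\epsilon/\tau$.

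By Lemma 5.3, $\sqrt{n(0)}\ge\sqrt2\,\sigma-C\epsilon$. The last term of (6.4) has norm $o(s)$ over $\{|z-q|<s\}$ as $s\to0$, so $n(q)\le n_+$. Since $q=3\tau$, the lemma follows. Q.E.D.

**Proof of Proposition 4.2** By (6.3) and Lemma 6.4,
$$\sigma\ge n_++n_-\ge2\sigma^2+(1-\sigma)^2-C\epsilon .$$
But
$$2\sigma^2+(1-\sigma)^2-\sigma=3\big(\sigma-\tfrac12\big)^2+\tfrac14 .$$
For small $\tau$ this is a contradiction. This proves Proposition 4.2, and with it Theorems 1 and 2. Q.E.D.
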